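# An effective Breuillard–Green–Tao theorem and a wider growth gap for groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finite $K$-approximate subgroup of an arbitrary group is covered by $\exp(K^{O(1)})$ translates of a coset nilprogression of rank $K^{O(1)}$. This makes the Breuillard–Green–Tao structure theorem effective. We also prove that a finitely generated group which is not virtually nilpotent has growth at least $n^{c(\log n)^{1/15}}$. The previous bound, due to Shalom and Tao, was $n^{c(\log\log n)^c}$.

## 1. Introduction

A subset of a group is *symmetric* if it contains $1$ and is closed under inverses. A *$K$-approximate group* is a finite symmetric set $A$ such that $A^2$ is covered by at most $K$ left translates of $A$.

Let $H$ be a finite subgroup, let $u_1,\dots,u_r$ be group elements, and put $\Gamma_i=\langle H,u_1,\dots,u_i\rangle$ for $0\le i\le r$. Suppose that each $\Gamma_i$ is normal in $\Gamma=\Gamma_r$ and that each $\Gamma_i/\Gamma_{i-1}$ is central in $\Gamma/\Gamma_{i-1}$. Given $N_1,\dots,N_r\ge1$, consider the products $hw$, where $h\in H$ and $w$ is a word in which $u_i^{\pm1}$ occurs at most $N_i$ times for each $i$. We call this set a *coset nilprogression of rank $r$*.

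It generates $\Gamma$, and $\Gamma/H$ is nilpotent of step at most $r$. The centralizer of $H$ in $\Gamma$ is nilpotent and has finite index, so $\Gamma$ is virtually nilpotent.

### Previous results

Building on work of Hrushovski [8], Breuillard, Green and Tao [3] proved that a $K$-approximate group $A$ is covered by $O_K(1)$ translates of a coset nilprogression of rank $O_K(1)$ contained in $A^4$. Their proof uses ultrafilters. In their words, their methods "give no quantitative bounds on the covering number whatsoever" [3, Remark 1.8].

Effective bounds are known in special classes, including abelian groups [6, 13], linear groups [2, 4, 12] and residually nilpotent groups [16]. To our knowledge, none was known for arbitrary groups. The ineffectivity is inherited by many applications; see for example [10].

Shalom and Tao [14] made Gromov's polynomial growth theorem [7] quantitative, refining Kleiner's proof [9]. They showed that $\langle S\rangle$ is virtually nilpotent if $|S^n|\le n^d$ for one $n\ge\exp\exp(Cd^C)$. The resulting growth bound $n^{c(\log\log n)^c}$ is, to our knowledge, the best result for arbitrary groups towards Grigorchuk's gap conjecture. See [5] for recent conditional progress on residually finite groups. Under the weaker hypothesis $|S^n|\le n^d|S|$, virtual nilpotence is known with an ineffective threshold for $n$ [3, Theorem 1.13].

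The generalized Margulis lemma [3, Corollary 1.15] is also ineffective. An, Jing, Tran and Zhang [1] made it effective for discrete subgroups of almost-connected groups, with radius $K^{-\exp(C\log^4K\log\log K)}$.

### New results

All constants $C$, $c$, $n_0$ and all implied constants are absolute and effectively computable. Logarithms are to base $2$.

**Theorem A.** *Let $K\ge2$ and let $A$ be a $K$-approximate subgroup of any group. Then $A^4$ contains a coset nilprogression $\mathcal P$ of rank at most $K^C$ such that $A$ is covered by at most $\exp(K^C)$ left translates of $\mathcal P$.*

**Theorem B.** *Let $d\ge1$, and let $S$ be a finite symmetric generating set of a group $G$. Suppose that $|S^n|\le n^d|S|$ for some $n\ge\exp(Cd^{15})$. Then $S^n$ contains a coset nilprogression of rank at most $Cd^{15}$ which generates a subgroup of index at most $\exp(Cd^{15})$. In particular, $G$ is virtually nilpotent.*

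**Corollary C.** *If $S$ is finite and symmetric and $\langle S\rangle$ is not virtually nilpotent, then $|S^n|\ge n^{c(\log n)^{1/15}}|S|$ for all $n\ge n_0$.*

**Corollary D.** *Let a group act by isometries on a metric space. Fix a point $x$, and assume that $S_r=\{g:\operatorname{dist}(x,gx)\le r\}$ is finite for every $r$. Let $K\ge 2$, and take all balls to be closed.*

1. *If $B(x,4)$ is covered by $K$ balls of radius $1$, put $M=\exp(K^C)$.*
2. *If every ball of radius $2r\le1$ is covered by $K$ balls of radius $r$, put $M=\exp(C\log^{15}K)$.*

*In either case, for $0<\varepsilon\le1/M$ the group $\langle S_\varepsilon\rangle$ has a finite-by-nilpotent subgroup of index at most $M$.*

We do not claim that these bounds are optimal. We also do not recover the logarithmic rank bound of [3, Remark 1.9], which comes with an ineffective covering number, or the step bound $\log^2K$ of [1].

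### Method

Our starting point is an idea from [1]: volume alone bounds the dimension of a linear model, and such a model can replace the ineffective structure theory. In [1], doubling $K$ bounds the dimension $k$ of the noncompact part of a connected group by $\log K$. The compact part is then controlled through its action on a $k$-dimensional space, which adds only $O(k^2)$ dimensions.

An abstract group has no ambient Lie group, so we use an almost invariant finite-dimensional subspace of its regular representation. In Section 4 this subspace has dimension $K^{O(1)}$. In Section 5 it has dimension $k=d^{O(1)}$, and we count translation and rotation parts as in [1]. Section 3 shows that polynomial accuracy is enough to recover exact algebraic structure.

Section 3 adapts Gleason's convolution argument and the escape norm, as presented in [3, 15], together with the short-basis method of Bieberbach and Gromov. The spectral cut in Section 4 is a finitary form of the Peter–Weyl step in Yamabe's theorem (see [15]). The covariance operators in Section 5 are inspired by Ozawa [11]. The proofs do not rely on any theorem from these works.

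## 2. Preliminaries

A *length* on a group $G$ is a function $\ell:G\to[0,\infty)$ with $\ell(1)=0$, $\ell(g^{-1})=\ell(g)$ and $\ell(gh)\le\ell(g)+\ell(h)$. Write $B_\ell(r)=\{g:\ell(g)\le r\}$.

Hilbert spaces are real, and operators carry the operator norm. The group $G$ acts on $L^2(G)$ by $(gf)(x)=f(g^{-1}x)$. We use the identity

$$g-1=\frac1n(g^n-1)-\frac1n\sum_{i=0}^{n-1}(g^i-1)(g-1).\tag{1}$$

We also use the standard fact that the unit ball of a $k$-dimensional normed space is covered by at most $(1+2/\varepsilon)^k$ balls of radius $\varepsilon$.

**Lemma 2.1.** *Let $g$ be an orthogonal operator and $P$ an orthogonal projection, with $\|(g^i-1)P\|\le1/2$ for $1\le i\le n$. Then every vector or bounded operator $\xi$ satisfies*
$$\|(g-1)\xi\|\le\tfrac2n\|(g^n-1)\xi\|+4\|(1-P)(g-1)\xi\|.$$

*Proof.* Apply (1) to $\xi$, and use
$$\|(g^i-1)(g-1)\xi\|\le\tfrac12\|(g-1)\xi\|+2\|(1-P)(g-1)\xi\|.\qquad\blacksquare$$

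**Lemma 2.2.** *Let $M$ be positive semidefinite, of finite rank and of trace at most $t$. Let $0<\tau\le t$. Then $M$ has a spectral projection $P$ of rank at most $t/\tau$ such that $M\ge\tau$ on the range of $P$, $\|(1-P)M\|\le2\tau$, and*
$$\|gP-Pg\|\le4t\tau^{-2}\|gM-Mg\|\quad\text{for every orthogonal }g.$$

*Proof.* This is the Davis–Kahan argument. At most $t/\tau$ eigenvalues are at least $\tau$. Hence $[\tau,2\tau]$ contains an interval $(a,a+\gamma)$ free of eigenvalues, with $\gamma=\tau^2/(2t)$. Let $P$ be the projection for the eigenvalues greater than $a$.

For $V=(1-P)gP$ we have
$$VM-MV=(1-P)(gM-Mg)P,\qquad \|VM\|\ge(a+\gamma)\|V\|,\qquad\|MV\|\le a\|V\|.$$
So $\|V\|\le\|gM-Mg\|/\gamma$. Applying this to $g^{-1}$ and taking adjoints gives the same bound for $Pg(1-P)$. Finally, $gP-Pg=V-Pg(1-P)$. ∎

**Lemma 2.3.**

(a) *If $Y$ is finite and symmetric and $|AY|\le m|Y|$, then $A$ is covered by at most $m$ left translates of $Y^2$.*

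(b) *If $S$ is a symmetric generating set of $G$ and $S^m$ meets at most $m$ left cosets of a subgroup $\Gamma$, then $S^m\Gamma=G$.*

*Proof.* Part (a) is Ruzsa's covering lemma: take a maximal disjoint family of sets $aY$ with $a\in A$. For (b), the sets $S^j\Gamma$, $j\ge 0$, increase strictly until they equal $G$. ∎

## 3. Trapping lengths

**Definition.** Let $Q\ge64$ be an integer. A length $\ell$ is *$Q$-trapping* if it satisfies the following two conditions.

- **(T1)** $B_\ell(1)$ is finite, and $|B_\ell(1)|\le2^Q|B_\ell(1/32)|$.
- **(T2)** For every $n\ge1$, if $\ell(g^i)\le1$ for $1\le i\le n$, then $\ell(g)\le Q/n+Q^{-7}$.

**Proposition 3.1.** *Let $\ell$ be $Q$-trapping, and suppose that $|B_\ell(1)|\le2^\Theta|B_\ell(Q^{-180})|$ with $\Theta\ge1$. Then there are a symmetric set $Y$ and a coset nilprogression $\mathcal P$ of rank $r$ such that*
$$Y^2\subseteq\mathcal P\subseteq B_\ell(1),\qquad r+\log\frac{|B_\ell(1)|}{|Y|}=O(\Theta\log(\Theta Q)).$$

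We first remove the additive error in (T2).

**Lemma 3.2.** *Let $\ell$ be $Q$-trapping and put $L=Q^{29}$. There is a length $\nu$ with the following properties.*

- **(G1)** *$\nu\le L\ell$, and $\nu(g)<1$ implies $\ell(g)\le Q^{-2}$.*
- **(G2)** *If $n\ge 1$ and $n\nu(g)\le1/2$, then $\nu(g^n)\ge n\nu(g)/L$.*
- **(G3)** *If $\nu(g),\nu(h)<1$, then $\nu([g,h])\le L\nu(g)\nu(h)$, where $[g,h]=g^{-1}h^{-1}gh$.*

*Proof.* **Bump functions.** Apply (T1) and the pigeonhole principle to the radii $1/32+jQ^{-2}$, $0\le j\le Q$. This gives balls $B=B_\ell(a)$ and $B^+=B_\ell(a+Q^{-2})\subseteq B_\ell(1/16)$ with $|B^+|\le2|B|$. In this proof, we normalize counting measure so that $B$ has mass $1$.

Call $f:G\to[0,1]$ a *bump* if it equals $1$ on $B$ and vanishes outside $B^+$. Suppose that $\delta$ is a length, that $t>0$, and that $\delta(g)<t$ implies $\ell(g)\le Q^{-2}$. Then
$$f_{\delta,t}(x)=\max\Big(0,\;1-t^{-1}\min_{b\in B}\delta(xb^{-1})\Big)$$
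is a bump. The function $(g-1)f_{\delta,t}$ is bounded by $\delta(g)/t$, and its support has mass at most $4$. Hence
$$\|(g-1)f_{\delta,t}\|\le2\delta(g)/t.\tag{2}$$
For any two bumps $\psi,\chi$, the function $\phi(x)=\langle x\psi,\chi\rangle$ satisfies
$$0\le\phi\le2,\qquad\phi(1)\ge1,\qquad\phi(x)=0\ \text{ if }\ \ell(x)>1/8.\tag{3}$$

**Escape times.** Put $e(g)=1/n$, where $n$ is the least positive integer with $\ell(g^n)>1/2$. Put $e(g)=0$ if there is no such $n$. Then $e(g^{-1})=e(g)\le2\ell(g)$.

Let $\ell(x)\le1/4$. If $i\ge0$ and $N\ge1$ are integers with $iNe(g)<1$, then the first $N$ powers of $xg^ix^{-1}$ lie in $B_\ell(1)$. By (T2),
$$\ell(xg^ix^{-1})\le Q/N+Q^{-7}.\tag{4}$$
Taking $N=Q^2$ gives
$$e(xgx^{-1})\le Q^2e(g)\qquad\text{when }\ell(x)\le1/4.\tag{5}$$

**The main estimate.** For $0\le\varepsilon<1$, define the length
$$\delta_\varepsilon(g)=\inf\Big\{\sum_{j=1}^k(e(g_j)+\varepsilon):k\ge0,\ g=g_1\cdots g_k\Big\}.$$
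Fix $\varepsilon>0$, and let $t=\min\big(1,\inf\{\delta_\varepsilon(g):\ell(g)>Q^{-2}\}\big)$. Then $t\ge\varepsilon$. We claim that $t\ge Q^{-13}$.

Take $\psi=f_{\delta_\varepsilon,t}$ and $\chi=f_{\ell,Q^{-2}}$ in (3). Let $\ell(x)\le1/4$, and let $n\ge1$ satisfy $(n-1)Q^8e(g)<1$. By (1), (2), and (4) with $N=Q^8$,
$$
\begin{aligned}
|\phi(xg)-\phi(x)|&\le\frac2n+\max_{0\le i<n}\big|\langle x(g-1)\psi,\,(xg^{-i}x^{-1}-1)\chi\rangle\big|\\
&\le\frac2n+\frac{2\delta_\varepsilon(g)}t\cdot4Q^{-5}.
\end{aligned}
$$
Choose $n=\lceil1/(Q^8e(g))\rceil$, or let $n\to\infty$ if $e(g)=0$. We obtain
$$|\phi(xg)-\phi(x)|\le\lambda(e(g)+\varepsilon),\qquad\lambda=2Q^8+8Q^{-5}/t.$$
The same bound holds when $\ell(xg)\le1/4$, by applying it to the pair $(xg,g^{-1})$. In the remaining case both values of $\phi$ vanish. Telescoping now gives $|\phi(g)-\phi(1)|\le\lambda\delta_\varepsilon(g)$ for all $g$.

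If $\delta_\varepsilon(g)<1/(\lambda Q^4)$, then $\phi(g^i)>0$ for $1\le i\le Q^4$. By (3) and (T2), $\ell(g)\le Q^{-3}+Q^{-7}\le Q^{-2}$. Therefore $t\ge1/(\lambda Q^4)$, that is, $2Q^{12}t+8/Q\ge1$. The claim follows.

**Properties (G1) and (G2).** Put $\nu=Q^{13}\delta_0$. If $\nu(g)<1$, then $\delta_\varepsilon(g)<Q^{-13}$ for small $\varepsilon$, so $\ell(g)\le Q^{-2}$ by the claim. Also $\nu\le Q^{13}e\le L\ell$. This proves (G1).

If $e(g)=1/m$, then $1\le\nu(g^m)\le m\nu(g)$. Thus
$$e\le\nu\le Q^{13}e.\tag{6}$$
If in addition $n\nu(g)\le1/2$, then dividing $m$ by $n$ with remainder gives
$$1\le\nu(g^m)\le(m/n)\nu(g^n)+1/2.$$
So $\nu(g^n)\ge ne(g)/2\ge n\nu(g)/L$. This proves (G2), the case $e(g)=0$ being trivial.

**Property (G3).** Now take $\psi=\chi=f_{\nu,1}$ in (3), and let $\nu(g),\nu(h)<1$. By (G1), both $\phi(xgh)$ and $\phi(xhg)$ vanish unless $\ell(x)\le1/4$. For such $x$, (2), (5) and (6) give
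$$|\langle x(g-1)(h-1)\psi,\psi\rangle|\le4\nu(h)\nu(xgx^{-1})\le4Q^{15}\nu(g)\nu(h).$$
We have $gh-hg=(g-1)(h-1)-(h-1)(g-1)$. Substituting $y=xhg$, we get
$$|\phi(y[g,h])-\phi(y)|\le8Q^{15}\nu(g)\nu(h)\quad\text{for all }y\in G.$$
If $e([g,h])=1/m$, then $\phi([g,h]^m)=0$ while $\phi(1)\ge1$. Hence $e([g,h])\le8Q^{15}\nu(g)\nu(h)$, and (6) gives (G3). ∎

*Proof of Proposition 3.1.* Let $\nu$ and $L$ be as in Lemma 3.2, and write $U(s)=B_\nu(s)$. For $s<1$, this is a subset of the finite set $B_\ell(1)$.

**Step 1: rearranging products.** Consider a product whose factors have total $\nu$-length at most $s\le1/L$. Swapping two adjacent factors $a,b$ multiplies it on the right by $v^{-1}cv=c[c,v]$, where $c=[a,b]^{\pm1}$ and $\nu(v)\le s$. By (G3), this element has length at most $2L\nu(a)\nu(b)$.

Any reordering can be achieved by swapping each pair of factors at most once. It therefore changes the length of the product by at most $Ls^2$. Together with (G2), this gives
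$$\nu(x_1^n\cdots x_k^n)\ge\frac nL\,\nu(x_1\cdots x_k)-Ls^2\qquad\text{if }\ n\sum_j\nu(x_j)\le s\le\frac1L.\tag{7}$$

**Step 2: doubling at all small scales.** We claim that
$$|U(s)|\le2^\Theta|U(s/2)|\qquad(0<s\le L^{-3}).\tag{8}$$
Let $F\subseteq U(s)$ be maximal subject to $\nu(x^{-1}y)>s/2$ for distinct $x,y\in F$. Put $n=\lfloor L^{-3}/s\rfloor$. By (7), distinct $x,y\in F$ satisfy
$$\nu(x^{-n}y^n)\ge L^{-4}/4-4L^{-5}>2L^{-5}.$$
So the sets $x^nU(L^{-5})$, $x\in F$, are disjoint subsets of $B_\ell(1)$. By (G1), $U(L^{-5})\supseteq B_\ell(Q^{-180})$, and hence $|F|\le2^\Theta$. By maximality, $U(s)\subseteq FU(s/2)$, which proves (8).

**Step 3: a short basis.** Choose a positive integer $p=O(\Theta\log(\Theta Q))$ with $p>\Theta\lceil\log(20pL)\rceil$, and put $\rho=(pL)^{-4}$. The set $H=U(0)$ is a finite subgroup. By (G3), it is normal in $\Gamma=\langle U(\rho)\rangle$.

Suppose that $u_1,\dots,u_{i-1}$ have been chosen. Let $w_{i-1}(g)\in[0,\infty]$ be the least total $\nu$-length of a factorization of $g$ into elements of $H\cup\{u_1^{\pm1},\dots,u_{i-1}^{\pm1}\}$. Choose $u_i\in U(\rho)$ of least $\nu$-length subject to
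$$w_{i-1}(u_i)>8p\,\nu(u_i),$$
and stop if there is no such element. No element is chosen twice, so the process stops, say after $r$ steps. We have $0<\nu(u_1)\le\dots\le\nu(u_r)$, and
$$\nu(y)<\nu(u_i)\ \Longrightarrow\ w_{i-1}(y)\le8p\,\nu(y).\tag{9}$$

We claim that $r<p$. Suppose otherwise. Choose powers of two $n_i$ with $\rho/2<n_i\nu(u_i)\le\rho$. Then $n_i$ divides $n_j$ whenever $j<i$. For $\omega\in\{0,1\}^p$, put
$$z_\omega=u_p^{\omega_pn_p}\cdots u_1^{\omega_1n_1}\in U(p\rho).$$
Let $\omega\ne\omega'$, and let $i$ be the largest index at which they differ. Then $z_\omega^{-1}z_{\omega'}=x_1^{n_i}\cdots x_k^{n_i}$ with $k\le2p$. Here one of the $x$'s is $u_i^{\pm1}$. Each of the others has the form $u_j^{\pm n_j/n_i}$ with $j<i$, and so satisfies
$$\nu(x)\le w_{i-1}(x)\le\rho/n_i<2\nu(u_i).$$

Let $y=x_1\cdots x_k$. If $\nu(y)\le\nu(u_i)/2$, then (9) gives
$$w_{i-1}(u_i)\le w_{i-1}(y)+4p\,\nu(u_i)\le8p\,\nu(u_i),$$
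contrary to the choice of $u_i$. Hence $\nu(y)>\nu(u_i)/2$, and (7) yields
$$\nu(z_\omega^{-1}z_{\omega'})\ge\frac\rho{4L}-4Lp^2\rho^2>\frac\rho{5L}.$$
Thus $U(2p\rho)$ contains $2^p$ disjoint translates of $U(\rho/(10L))$. This contradicts (8) and the choice of $p$.

**Step 4: the progression.** Put $\Gamma_i=\langle H,u_1,\dots,u_i\rangle$. For $g\in U(\rho)$, (G3) gives $\nu([u_i,g])<\nu(u_i)$, so $[u_i,g]\in\Gamma_{i-1}$ by (9). By induction on $i$, the subgroup $\Gamma_i$ is normal in $\Gamma$, and $\Gamma_i/\Gamma_{i-1}$ is central in $\Gamma/\Gamma_{i-1}$.

Let $\mathcal P$ be the coset nilprogression with $N_i=8p\rho/\nu(u_i)$. Since the process stopped, $w_r\le8p\rho$ on $U(\rho)$. Therefore
$$U(\rho)\subseteq\mathcal P\subseteq U(8p^2\rho)\subseteq B_\ell(1).$$
Take $Y=U(\rho/2)$. By (8),
$$|Y|\ge2^{-O(\Theta\log(pL))}|U(L^{-3})|\ge2^{-O(\Theta\log(\Theta Q))}|B_\ell(1)|.\qquad\blacksquare$$

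## 4. Proof of Theorem A

Recall that $|A^j|\le K^{j-1}|A|$. On $L^2(G)$, with counting measure, define
$$Rf(x)=\frac1{|A|}\sum_{a\in A}f(xa),\qquad T=R^2.$$
The operator $R$ is a self-adjoint contraction that commutes with the left action of $G$. It preserves nonnegativity and sums, and it maps functions supported in $A^j$ to functions supported in $A^{j+1}$.

Let $E_j$ be multiplication by $1_{A^j}$. For $j\ge1$, define the length
$$\sigma_j(g)=\|(g-1)TE_j\|.$$

**Lemma 4.1.**

(a) *If $\sigma_j(g)<1/K$, then $g\in A^4$.*

(b) *For $0<\varepsilon\le1$, we have $|B_{\sigma_j}(\varepsilon)|\ge2^{-2^{14}K^{2j+2}\varepsilon^{-5}}|A|$.*

*Proof.* (a) By Cauchy–Schwarz, $\langle T1_A,1_A\rangle=\|R1_A\|^2\ge|A|^2/|A^2|\ge|A|/K$. Hence $\langle gT1_A,1_A\rangle>0$, so $gA^3$ meets $A$.

(b) For $a\in A$ we have $aTE_j=(RE_{j+2})\,a\,(RE_j)$. Both outer factors have squared Hilbert–Schmidt norm at most $|A^{j+2}|/|A|\le K^{j+1}$. Delete their singular values below $\varepsilon/8$. This gives contractions $V,V'$ of rank at most $k=64K^{j+1}\varepsilon^{-2}$ with $\|aTE_j-VaV'\|\le\varepsilon/4$.

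The operators $VaV'$ lie in the unit ball of a space of dimension at most $k^2$. Cover this ball by at most $(9/\varepsilon)^{k^2}$ balls of radius $\varepsilon/4$. If $a$ and $a'$ give operators in the same ball, then $\sigma_j(a^{-1}a')\le\varepsilon$. The result follows from the pigeonhole principle and the bound $\log(9/\varepsilon)\le4/\varepsilon$. ∎

Fix
$$m=125,\qquad Z=\lceil K\rceil^{20m},\qquad Q=Z^{17}.$$

**An almost invariant cutoff.** Put $u=T^m1_A$ and $\beta(g)=\|(g-1)u\|/|A|^{1/2}$. Clearly $\beta\le\sigma_{9m}$. We claim that
$$\sigma_{3m}(g^i)\le5/Z\ \text{ for }1\le i\le n\quad\Longrightarrow\quad\beta(g)\le1/n+2(5/Z)^m.\tag{10}$$
Indeed, $g\in A^4$ by Lemma 4.1(a). So for $0\le j<m$, both $T^j1_A$ and $(g-1)T^j1_A$ are supported in $A^{3m}$. Put $\beta_j=\|(g-1)T^j1_A\|/|A|^{1/2}$. Applying (1) to $T^{j+1}1_A$, and commuting $g-1$ with $T$, gives
$$\beta_{j+1}\le(5/Z)(1/n+\beta_j).$$
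Since $\beta_0\le2$ and $5/Z\le1/2$, the claim follows.

Now define
$$\psi(x)=|A|^{-1}\langle x1_{A^{6m}},u\rangle.$$
The function $u$ is nonnegative, has sum $|A|$, and is supported in $A^{2m+1}$. Therefore $0\le\psi\le1$, $\psi=1$ on $A^{3m+2}$, and $\psi=0$ outside $A^{9m}$. By Cauchy–Schwarz,
$$\|g\psi-\psi\|_\infty\le K^{3m}\beta(g).\tag{11}$$

**The length.** Let $\Psi$ be multiplication by $\psi$, and put $M=\Psi T\Psi$. This is a positive semidefinite contraction of finite rank, and
$$\operatorname{tr}M=|A|^{-1}\sum_x\psi(x)^2\le Z,\qquad ME_{3m}=TE_{3m}.$$
Let $P$ be given by Lemma 2.2 with $t=Z$ and $\tau=1/Z$. Define
$$\ell(g)=Z\|(g-1)P\|.$$
We need three estimates.

First, $g\Psi g^{-1}$ is multiplication by $g\psi$, and $T$ commutes with $g$. So (11) gives $\|gM-Mg\|\le2K^{3m}\beta(g)$. By Lemma 2.2,
$$\|gP-Pg\|\le Z^4\beta(g).\tag{12}$$

Second,
$$\sigma_{3m}(g)\le\|(g-1)M\|\le\|(g-1)P\|+2\|(1-P)M\|\le(\ell(g)+4)/Z.\tag{13}$$
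In particular, $B_\ell(1)\subseteq A^4$ by Lemma 4.1(a).

Third, we have $(g-1)M=(g\Psi g^{-1}-\Psi)gT\Psi+\Psi(g-1)T\Psi$. Since $M\ge1/Z$ on the range of $P$,
$$\ell(g)\le Z^2\|(g-1)M\|\le Z^2(K^{3m}+1)\sigma_{9m}(g)\le Z^3\sigma_{9m}(g).\tag{14}$$

**Verification of (T1).** By (14), Lemma 4.1(b), and the bound $2^{14}K^{18m+2}\le Z$,
$$|B_\ell(\varepsilon)|\ge2^{-Z^{16}\varepsilon^{-5}}|A|\qquad(0<\varepsilon\le1).\tag{15}$$
Since $|B_\ell(1)|\le K^3|A|$ and $2^{25}Z^{16}+3\log K\le Q$, condition (T1) holds.

**Verification of (T2).** Suppose that $\ell(g^i)\le1$ for $1\le i\le n$. By (13), the hypothesis of (10) holds. Apply Lemma 2.1 with $\xi=P$, and then use (12) and (10):
$$\ell(g)\le\frac2n+4Z^5\beta(g)\le\frac{Z^6}n+8\cdot5^mZ^{5-m}\le\frac Qn+Z^{-119}=\frac Qn+Q^{-7}.$$

**Conclusion.** By (15), Proposition 3.1 applies with $\Theta=Q^{901}=K^{O(1)}$. We obtain $Y^2\subseteq\mathcal P\subseteq A^4$, where $\mathcal P$ has rank $K^{O(1)}$ and $|Y|\ge\exp(-K^{O(1)})|A|$. Since $|AY|\le K^4|A|$, Lemma 2.3(a) completes the proof. ∎

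## 5. Proof of Theorem B

The subspace in Section 4 has dimension polynomial in the doubling constant. Under a growth hypothesis, we can find one of polylogarithmic dimension.

In this section $|g|$ denotes word length with respect to a finite symmetric generating set $X$. We write $h(t)=\max(0,\min(1,t))$.

### 5.1. Flattening an orbit

**Lemma 5.1.** *Let $s\ge30$ and $1\le D\le2^s$ be integers. Put $M=2^{11s^2}$, and suppose that $|X^M|\le2^D|X|$. Let $v\in L^2(G)$ satisfy $\|gv-v\|\le1$ for all $g\in X$.*

*Then there are a vector $v'$ with $\|v'-v\|\le M$ and an orthogonal projection $P$ of rank at most $7200sD^2$ such that, for all $g\in X$,*
$$\|gv'-v'\|\le15sD,\qquad\|(1-P)(gv'-v')\|\le2^{-s},\qquad\|gP-Pg\|\le2^{-s}.$$

*Proof.* Put $W=2^{5s}$ and $\tau=(60D)^{-2}$. The hypotheses imply that $W\ge64\tau^{-2}$ and $W\ge180sD^22^s$.

For $0\le j\le s$, we construct a vector $v_j$ and a projection $P_j$ of rank at most $7200jD^2$ such that, for $g\in X$,
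$$
\begin{gathered}
\|gv_j-v_j\|\le1+14jD,\qquad\|(1-P_j)(gv_j-v_j)\|\le2^{-j},\\
\|gP_j-P_jg\|\le W^{-2(s-j)-1}.
\end{gathered}\tag{16}
$$
Start with $v_0=v$ and $P_0=0$. Given stage $j<s$, write
$$P=P_j,\quad\alpha=2^{-j},\quad w=W^{2(s-j)},\quad m=3Dw,\quad b(x)=xv_j-v_j,\quad c(x)=(1-P)b(x).$$
Note that $m\le M/4$.

Let $g\in X$ and $|x|\le m$. The identity $b(gx)=b(g)+gb(x)$ gives
$$c(gx)=c(g)+gc(x)+(gP-Pg)b(x).\tag{17}$$
The last term has norm at most $15sDm/(Ww)\le\alpha/4$. Consequently,
$$\|c(gx)-gc(x)\|\le2\alpha,\qquad\|c(x)\|\le2\alpha m,\tag{18}$$
where the second bound follows by iterating the first.

By the pigeonhole principle applied to the radii $1+2iw$, $0\le i\le D$, there is $r$ with $r+2w\le m$ and $|X^{r+2w}|\le2V$, where $V=|X^r|$. Put
$$f(x)=h\Big(\frac{r+w-|x|}w\Big),\qquad F(x)=h\Big(\frac{r+2w-|x|}w\Big).$$
For $g\in X$ we have the pointwise bounds $|gf-f|\le F/w$ and $|gF-F|\le1/w$. Both $F$ and $gF$ are supported in $X^{r+2w}$, and $\sum f\ge V$. Define
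$$v_{j+1}=v_j+\frac{\sum_xf(x)c(x)}{\sum_xf(x)},\qquad\Sigma=\frac1{V(2\alpha m)^2}\sum_xF(x)\,c(x)\otimes c(x).$$

The operator $\Sigma$ is positive semidefinite, has trace at most $2$, and has range in $\ker P$. Let $\Pi$ be its spectral projection from Lemma 2.2, with $t=2$ and our $\tau$. Then $\Pi$ has rank at most $7200D^2$, and $P_{j+1}=P+\Pi$ is an orthogonal projection. We check (16) at stage $j+1$, for $g\in X$.

**The first two bounds.** Averaging (17) against $f$ gives
$$gv_{j+1}-v_{j+1}=Pb(g)+y+y',\qquad y=\frac{\sum_x(gf-f)(x)c(x)}{\sum_xf(x)},\qquad\|y'\|\le\frac\alpha4.$$
By Cauchy–Schwarz, every vector $\xi$ satisfies
$$|\langle y,\xi\rangle|\le\frac1{Vw}\sum_xF(x)|\langle c(x),\xi\rangle|\le6\sqrt2\,\alpha D\,\langle\Sigma\xi,\xi\rangle^{1/2}.$$
Since $\|\Sigma\|\le2$ and $\|(1-\Pi)\Sigma\|\le2\tau$, we get $\|y\|\le12\alpha D$ and $\|(1-\Pi)y\|\le\alpha/5$. As $Py=0$, the first two bounds in (16) follow.

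**The third bound.** In the sum for $g\Sigma g^{-1}$, replace each $gc(x)$ by $c(gx)$. By (18), this changes the operator by at most
$$\frac{2V\cdot2\alpha\cdot4\alpha m}{V(2\alpha m)^2}=\frac4m.$$
The resulting operator is $\Sigma$ with $F$ replaced by $gF$, and it differs from $\Sigma$ by at most $2/w$. Hence $\|g\Sigma-\Sigma g\|\le4/w$. By Lemma 2.2,
$$\|gP_{j+1}-P_{j+1}g\|\le\frac1{Ww}+\frac{32}{\tau^2w}\le\frac Ww,$$
as required.

Finally, $\|v_{j+1}-v_j\|\le2\alpha m\le2^{-j-1}M$. So $v'=v_s$ and $P=P_s$ have the stated properties. ∎

### 5.2. Completion of the proof

Let $\kappa=\max(\kappa_0,\lceil6d\rceil)$, where $\kappa_0$ is a sufficiently large absolute integer. Choose $C$ so that the hypothesis gives $n\ge2^{3\kappa^{15}}$. Fix
$$s=\lceil\kappa^{1.01}\rceil,\quad D=11\kappa s^2,\quad M=2^{11s^2},\quad E=\lceil8\kappa\log\kappa\rceil,\quad Q=\kappa^{15},\quad\eta=Q^{-180}.$$

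**Step 1: an extremal generating set.** Let $m$ be the largest power of two with $m^2\le n$. Then $n\le m^3$, so $m\ge2^{\kappa^{15}}$.

Consider the finitely many pairs $(X,N)$ in which $X\supseteq S^m$ is symmetric, $N\le m$ is a power of two, and $X^N\subseteq S^n$. Choose a pair that minimizes
$$\frac{|X^N|}{N^\kappa|X|}.$$
This quantity is always at least $N^{-\kappa}$. For the pair $(S^m,m)$ it is at most $m^{3d-\kappa}\le m^{-\kappa/2}$. Hence $N\ge\sqrt m\ge2^{\kappa^{15}/2}$.

Comparison with $(X,N/4)$ gives $|X^N|\le4^\kappa|X^{N/4}|$. If $q\le N$ is a power of two and $X'\supseteq X$ is symmetric, then comparison with $(X',N/q)$ gives
$$(X')^{N/q}\subseteq X^N\quad\Longrightarrow\quad|X'|\le q^\kappa|X|.\tag{19}$$
In particular, $|X^M|\le M^\kappa|X|=2^D|X|$.

**Step 2: the linear model.** Put $w=\lfloor N/(8\kappa)\rfloor$. By the pigeonhole principle applied to the radii $N/4+iw$, $0\le i\le2\kappa$, there is $r$ with $r+w\le N/2$ and $|X^{r+w}|\le2|X^r|$. Set
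$$f(x)=h\big((r+w-|x|)/w\big),\qquad v=\frac{w}{2\|f\|}f.$$
Then $\|gv-v\|\le1$ for $g\in X$. If $g\notin X^N$, then $gv$ and $v$ have disjoint supports, so $\|gv-v\|\ge w/2\ge N/(32\kappa)$.

Apply Lemma 5.1 to obtain $v'$ and a projection $P$ of rank $k=O(\kappa^{7.05})$. Put
$$\xi=v'/(15sD),\qquad b(g)=g\xi-\xi,\qquad\beta(g)=\|b(g)\|.$$
Then $\beta$ is a length, and for $g\in X$,
$$\beta(g)\le1,\qquad\|(1-P)b(g)\|\le2^{-s},\qquad\|gP-Pg\|\le2^{-s}.\tag{20}$$
Since $2\|v'-v\|\le2M\le N/(64\kappa)$, we have $\beta(g)\ge N/(960\kappa sD)$ for all $g\notin X^N$.

Let $q$ be a power of two with $\kappa^7/2<q\le\kappa^7$. Then $q>960\kappa sD(E+1)$, because the right side is $O(\kappa^{6.03}\log\kappa)$. It follows that $B_\beta(E+1)^{N/q}\subseteq X^N$. By (19),
$$B_\beta(E+1)\subseteq S^n,\qquad|B_\beta(E+1)|\le\kappa^{7\kappa}|X|<2^E|X|.\tag{21}$$

**Step 3: a gap in word lengths.** Put $\Lambda=4/\eta$ and $Y_i=X^{\Lambda^i}\cap B_\beta(i+1)$. We have $Y_0=X$. By (21), there is $0\le i<E$ with $|Y_{i+1}|<2|Y_i|$. Put $J=\Lambda^{i+1}/2$.

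If $|g|\le J$ and $\beta(g)\le1$, then $gY_i$ and $Y_i$ both lie in $Y_{i+1}$, so they intersect. Therefore
$$|g|\le J\ \text{ and }\ \beta(g)\le1\quad\Longrightarrow\quad|g|\le2\Lambda^i=\eta J.\tag{22}$$

We have $J\ge2/\eta$ and $\log J=O(\kappa\log^2\kappa)$. Hence $2J^22^{-s}\le\eta/8$.

Let $g=g_1\cdots g_t$ with $g_j\in X$ and $t\le J$. Then $b(g)=\sum_jg_1\cdots g_{j-1}b(g_j)$. Using (20) for each letter, we obtain
$$\|gP-Pg\|\le J2^{-s}\le\eta/8,\qquad\|(1-P)b(g)\|\le2J^22^{-s}\le\eta/8.\tag{23}$$

**Step 4: the trapping length.** Define
$$\ell(g)=\max\big(|g|/J,\ \beta(g),\ 2\|(g-1)P\|\big).$$
Suppose that $\ell(g^j)\le1$ for $1\le j\le t$. By (22), the first entry in the maximum is at most $\eta$. Lemma 2.1, applied to $\xi$ and to $P$, together with (23), bounds the other two entries by $2/t+\eta$. This proves (T2).

To bound volumes, send each $x\in X$ to its translation and rotation parts $(Pb(x),PxP)$. With the maximum of the two norms, these pairs lie in the unit ball of a space of dimension $k+k^2$.

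Let $\eta\le\varepsilon\le1$, and cover this ball by at most $(17/\varepsilon)^{k+k^2}$ balls of radius $\varepsilon/8$. If $x,y\in X$ land in the same ball, then (20) gives
$$\beta(x^{-1}y)\le\frac\varepsilon4+2\cdot2^{-s},\qquad2\|(x^{-1}y-1)P\|\le\frac\varepsilon2+4\cdot2^{-s}.$$
Also $|x^{-1}y|/J\le2/J\le\eta$. Hence $\ell(x^{-1}y)\le\varepsilon$. Combining this with (21),
$$(17/\varepsilon)^{-k-k^2}|X|\le|B_\ell(\varepsilon)|\le|B_\ell(1)|\le2^E|X|.\tag{24}$$
Since $k+k^2=O(\kappa^{14.1})$, condition (T1) holds.

**Step 5: conclusion.** By (24), Proposition 3.1 applies with $\Theta=O(\kappa^{14.1}\log\kappa)$. We obtain
$$Y^2\subseteq\mathcal P\subseteq B_\ell(1)\subseteq S^n,$$
where $\mathcal P$ has rank $O(\kappa^{14.2})$ and $|Y|\ge2^{-O(\kappa^{14.2})}|X|$.

Since $XY\subseteq B_\beta(2)$, we have $|XY|\le2^E|X|$. By Lemma 2.3(a), the set $X$ meets at most $2^{\kappa^{15}}\le m$ left cosets of $\langle\mathcal P\rangle$. As $X\supseteq S^m$, Lemma 2.3(b) shows that $[G:\langle\mathcal P\rangle]\le2^{\kappa^{15}}$. ∎

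## 6. Proofs of the corollaries

*Proof of Corollary C.* For large $n$, define $d\ge1$ by $n=\exp(Cd^{15})$. Theorem B gives $|S^n|>n^d|S|$. ∎

*Proof of Corollary D.* If $gx$ and $g'x$ lie in a common ball of radius $r$, then $g^{-1}g'\in S_{2r}$.

In case 1, it follows that $S_2^2\subseteq S_4$ is covered by $K$ left translates of $S_2$. By Theorem A, there is an integer $m\le\exp(K^C)$ such that $S_2$ is covered by $m$ left cosets of a finite-by-nilpotent group $\Gamma$. For $\varepsilon\le1/m$, we have $S_\varepsilon^m\subseteq S_2$. Now apply Lemma 2.3(b) to the subgroup $\Gamma\cap\langle S_\varepsilon\rangle$ of $\langle S_\varepsilon\rangle$.

In case 2, put $d=2\log K$, and let $n$ be the least power of two above the threshold in Theorem B. For $\varepsilon\le1/n$, the ball $B(x,n\varepsilon)$ is covered by $K^{1+\log n}\le n^d$ balls of radius $\varepsilon/2$. Hence $|S_\varepsilon^n|\le n^d|S_\varepsilon|$, and Theorem B applies. ∎

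## References

1. J. An, Y. Jing, C.-M. Tran and R. Zhang, *Small measure expansion in connected noncompact groups*, arXiv preprint, first posted in 2021.
2. E. Breuillard, B. Green and T. Tao, *Approximate subgroups of linear groups*, Geom. Funct. Anal. 21 (2011).
3. E. Breuillard, B. Green and T. Tao, *The structure of approximate groups*, Publ. Math. IHÉS 116 (2012), 115–221.
4. S. Eberhard, B. Murphy, L. Pyber and E. Szabó, *Growth in linear groups*, arXiv preprint (2021).
5. S. Eberhard, E. Maini, L. Sabatini and G. Tracey, *Diameter bounds for arbitrary finite groups and applications*, arXiv:2604.15303.
6. B. Green and I. Ruzsa, *Freiman's theorem in an arbitrary abelian group*, J. London Math. Soc. 75 (2007).
7. M. Gromov, *Groups of polynomial growth and expanding maps*, Publ. Math. IHÉS 53 (1981).
8. E. Hrushovski, *Stable group theory and approximate subgroups*, J. Amer. Math. Soc. 25 (2012), 189–243.
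9. B. Kleiner, *A new proof of Gromov's theorem on groups of polynomial growth*, J. Amer. Math. Soc. 23 (2010).
10. R. Lyons, A. Mann, R. Tessera and M. Tointon, *Explicit universal minimal constants for polynomial growth of groups*, arXiv:2010.05346.
11. N. Ozawa, *A functional analysis proof of Gromov's polynomial growth theorem*, Ann. Sci. Éc. Norm. Supér. 51 (2018).
12. L. Pyber and E. Szabó, *Growth in finite simple groups of Lie type*, J. Amer. Math. Soc. 29 (2016).
13. T. Sanders, *On the Bogolyubov–Ruzsa lemma*, Anal. PDE 5 (2012).
14. Y. Shalom and T. Tao, *A finitary version of Gromov's polynomial growth theorem*, Geom. Funct. Anal. 20 (2010), 1502–1547.
15. T. Tao, *Hilbert's Fifth Problem and Related Topics*, Amer. Math. Soc., 2014.
16. M. Tointon, *Approximate subgroups of residually nilpotent groups*, arXiv:1509.03876.
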